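\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title[The converse of the Andreotti--Grauert theorem]
{Diophantine necks and the converse of the Andreotti--Grauert theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

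\begin{abstract}
We show that cohomological $q$-completeness does not imply $q$-convexity,
even if corners are allowed. For each $n\geq 10$ we construct a complex
manifold $Y$ of dimension $n$ on which every coherent sheaf has vanishing
cohomology in all degrees $\geq\lfloor 2n/3\rfloor+3$, and which is not
$(n-1)$-convex with corners. We obtain $Y$ from a family of non-algebraic
tori by removing a family of Levi-flat hypersurfaces of some of the fibers.
These hypersurfaces fill a neck whose width depends on a parameter. An
exhaustion function detects this dependence. Owing to a Diophantine
condition, coherent cohomology of high degree does not.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the converse of the vanishing theorem of Andreotti and
Grauert. Our main result says that it fails by a wide margin.

\begin{theorem}\label{thm:main}
For each integer $n\geq 10$, there exists a connected complex manifold $Y$ of
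dimension $n$ with the following two properties:\\
$(i)$ $H^j(Y,\cF)=0$ for every coherent analytic sheaf $\cF$ on $Y$ and every
$j\geq\lfloor 2n/3\rfloor+3$.\\
$(ii)$ $Y$ is not $(n-1)$-convex with corners. In particular, $Y$ is neither
$q$-convex nor $q$-complete for any $q<n$.
\end{theorem}

Here a smooth real function on an $n$-dimensional manifold is called
$q$-convex if its Levi form has at least $n-q+1$ positive eigenvalues at each
point. A continuous function is $q$-convex with corners if it is locally the
maximum of finitely many $q$-convex functions. A manifold is $q$-complete if
it has a $q$-convex exhaustion function, and $q$-convex if it has an
exhaustion function which is $q$-convex outside a compact set. The notions
``with corners'' are defined in the same way.

Andreotti and Grauert \cite{AG} proved that a $q$-complete manifold is
\emph{cohomologically $q$-complete}: the groups $H^j$ of all coherent sheaves
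vanish for $j\geq q$. They also proved that a $q$-convex manifold is
\emph{cohomologically $q$-convex}: these groups are finite dimensional.
Whether the converse statements hold is a classical problem which goes back
to their paper. Taking $n=q+1$ in Theorem \ref{thm:main}, we obtain a negative
answer to both.

\begin{corollary}\label{cor:main}
For every $q\geq 9$, there exists a cohomologically $q$-complete manifold
which is not $q$-convex with corners. Moreover, there is no constant $c$ such
that every cohomologically $q$-complete manifold is $(q+c)$-convex with
corners.
\end{corollary}

Property $(ii)$ is the worst possible behavior, since every connected
non-compact manifold of dimension $n$ is $n$-complete \cite{GW}.

The idea comes from the gluing construction of K3 surfaces by Koike and
Uehara \cite{KU}. They glue two open surfaces along a \emph{neck}, a flat
annulus bundle over an elliptic curve with Diophantine monodromy, which is
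supplied by Arnol'd's theorem \cite{Ar}. The neck is filled by compact
Levi-flat hypersurfaces with dense leaves. Consequently it has only constant
holomorphic functions, whatever its width is \cite[Lemma 2.2]{KU}. We use a
higher dimensional neck, and we extend this independence of the width to all
cohomology groups, with holomorphic parameters. The width can then be an
arbitrary smooth function of the parameters, and we give it a strict maximum.

More precisely, we take a complex torus $A$, a compact manifold $M$ fibered in
copies of $A$, and $X:=M\times\C^N$. One fiber of $M$ contains a real subtorus
$T$ of codimension one. For each $w\in\C^N$, let $D_w$ be the union of the
translates of $T$ in this fiber up to a distance $\beta(w)$. Then
\[
Y:=X\setminus\bigcup_{w\in\C^N}\bigl(D_w\times\{w\}\bigr).
\]
The torus $T$ has to satisfy the following condition.

\begin{definition}\label{def:dioph}
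Let $T=(\Lambda_0\otimes\R)/\Lambda_0$ be a real subtorus of a complex torus,
and let $v$ be a vector with $\C v\subset\Lambda_0\otimes\R$. Fix a norm on
$\Lambda_0^*:={\rm Hom}(\Lambda_0,\Z)$. We call $(T,v)$ \emph{Diophantine} if
there are constants $c,\alpha>0$ such that
\[
|m(v)|+|m(\sqrt{-1}v)|\geq c\,|m|^{-\alpha}
\qquad\text{for all } m\in\Lambda_0^*\setminus\{0\}.
\]
\end{definition}

This condition controls the structure sheaf and its twists by torsion line
bundles, but not its twists by arbitrary flat line bundles. The main
difficulty is therefore that $(i)$ concerns \emph{all} coherent sheaves. We
overcome it by choosing $M$ with very few of them. Up to sheaves with small
support, a coherent sheaf on $Y$ extends to $X$. Along a general fiber $A$ it
is then built from flat line bundles, by the theorem below. Finally, the
monodromy of $M$ forces these line bundles to be torsion.

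\begin{theorem}[Voisin \cite{V1}, see also \cite{Ve}]\label{thm:voisin}
Let $A$ be a complex torus of dimension $g\geq 3$ with no non-zero rational
Hodge class of degree $2p$ for $0<p<g$. Then every reflexive coherent sheaf on
$A$ is locally free and is a successive extension of flat line bundles.
\end{theorem}

Let us compare Theorem \ref{thm:main} with earlier work. Cohomological
$q$-completeness implies $q$-completeness for $q=1$, by the theory of Stein
manifolds. It does so for every $q$ for domains with $C^2$ boundary in Stein
manifolds, by Eastwood and Vigna Suria \cite{EV}. Diederich and Forn{\ae}ss
\cite{DF} determined the loss in $q$ caused by smoothing corners, and
Matsumoto \cite{M} showed that the loss in cohomology can be smaller. On this
basis, Alaoui \cite{Al} has announced cohomologically $q$-complete open
subsets of $\C^n$ which are not $q$-complete. We have not verified these
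examples and do not use them. As we understand them, they are $q$-complete
with corners by construction. Our $Y$ violates the continuity principle for
complex hypersurfaces, which corners cannot repair. We know of no earlier
cohomologically $q$-complete manifold which is not $q$-convex with corners,
and of no earlier examples with a gap proportional to the dimension. The
converse problem for line bundles on compact manifolds, for which Ottem
\cite{O} gave counterexamples, is a different question.

Several ingredients are known. Tubes around real subtori were introduced by
Grauert \cite{G}. The computation of Dolbeault cohomology by Fourier series
and small divisors is that of Vogt \cite{Vg} and Kazama \cite{Ka} for toroidal
groups. The tori we use are those of Voisin \cite{V2}. For recent work on
necks without the Diophantine condition, see \cite{FT}.

Our method does not decide the following.

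\begin{question}
Does Corollary \ref{cor:main} hold for $2\leq q\leq 8$? Is there a K\"ahler
manifold with the properties in Theorem \ref{thm:main}?
\end{question}

The paper is arranged as follows. In \S\ref{sec:constr}, we construct $Y$ and
prove $(ii)$. In \S\ref{sec:neck}, we show that the cohomology of certain
sheaves does not depend on the width of the neck. In \S\ref{sec:sheaves}, we
reduce arbitrary coherent sheaves on $X$ to these. In \S\ref{sec:proof}, we
finish the proofs. The appendix collects the facts on the torus $A$.

\section{Construction of $Y$ and proof of Theorem \ref{thm:main} $(ii)$}
\label{sec:constr}

Fix $n\geq 10$, and put
\[
g:=\lceil n/3\rceil\geq 4,\qquad N:=n-2g,\qquad d_0:=g+N=\lfloor 2n/3\rfloor .
\]
Then $N\geq g-2\geq 2$, so that
\begin{equation}\label{eq:numbers}
2g\leq d_0+2 .
\end{equation}

\subsection{The torus $A$ and the neck}

Let $K$ be a totally imaginary number field of degree $2g$ whose Galois
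closure has the full symmetric group $\mathfrak{S}_{2g}$ as Galois group (see
\S\ref{app:field}). Choose embeddings $\sigma_1,\dots,\sigma_g\colon K\to\C$,
one from each conjugate pair. They map the ring of integers $O_K$ onto a
lattice $\Lambda\subset\C^g$. Put $A:=\C^g/\Lambda$.

By Lemma \ref{lem:hodge}, $A$ satisfies the assumption of Theorem
\ref{thm:voisin}, and every proper analytic subset of $A$ is finite. The
latter property is shared by all tori isogenous to $A$. By Dirichlet's
theorem there is a unit $\varepsilon\in O_K$ of infinite order. It acts on $A$
as an automorphism, and no conjugate of $\varepsilon$ is a root of unity.

For $\mu\in K$, consider the real linear form
\[
m_\mu(z):=2\,{\rm Re}\sum_{i=1}^g\sigma_i(\mu)z_i
\]
on $\C^g$. On $\Lambda=O_K$, this is the form
$\lambda\mapsto{\rm Tr}_{K/\Q}(\mu\lambda)$. Let $\xi$ be the positive
rational multiple of $m_1$ with $\xi(\Lambda)=\Z$, and let
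$x\colon A\to\R/\Z$ be the induced homomorphism. Its kernel is the real torus
\[
T=\ker\xi/\Lambda_0,\qquad \Lambda_0:=\Lambda\cap\ker\xi .
\]
The level sets of $x$ are Levi-flat. Their leaves are parallel to the complex
hyperplane $L:=\{z_1+\dots+z_g=0\}$. Put $v:=(1,-1,0,\dots,0)\in L$.

\begin{lemma}\label{lem:dioph}
The pair $(T,v)$ is Diophantine.
\end{lemma}

\begin{proof}
Let $m\in\Lambda_0^*\setminus\{0\}$. As $\Lambda/\Lambda_0$ is free, $m$ is the
restriction of some $m_\mu$ which is integral on $\Lambda$. Such $\mu$ form a
lattice in $K$, so $e\mu\in O_K$ for a positive integer $e$ independent of $m$.
The restriction of $m_\mu$ to $\ker\xi$ vanishes exactly when $\mu\in\Q$. Hence
$\mu\notin\Q$. Since the Galois group is $2$-transitive, the $2g$ conjugates of
$\mu$ are distinct. Thus
\[
\prod_{\sigma\neq\sigma'}\bigl(\sigma(e\mu)-\sigma'(e\mu)\bigr)
\]
is a non-zero rational integer, where $\sigma,\sigma'$ run over all embeddings
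of $K$. Each factor is linear in $\mu$ and vanishes on $\Q$. It is therefore a
linear function of $m$, and is $O(|m|)$. It follows that
$|\sigma_1(\mu)-\sigma_2(\mu)|\geq c|m|^{-\alpha}$ for some $c,\alpha>0$. Finally,
$m(v)-\sqrt{-1}\,m(\sqrt{-1}v)=2(\sigma_1(\mu)-\sigma_2(\mu))$.
\end{proof}

Put $I:=(-1/2,1/2)$. We call
\[
V:=x^{-1}(I)=\xi^{-1}(I)/\Lambda_0\subset A
\]
the neck, and regard $x$ as a function $V\to I$.

\begin{remark}
Take a primitive $\lambda\in\Lambda_0\setminus L$. The projection to $L$ along
$\C\lambda$ makes $V$ an annulus bundle with unitary monodromy over a complex
torus of dimension $g-1$. For $g=2$, this is the shape of the neck in
\cite{KU}.
\end{remark}

\subsection{The manifolds $M$, $X$ and $Y$}

Let $S:=\C^g/\Lambda$ be a second copy of $A$. Fix a surjective homomorphism
$\nu\colon\Lambda\to\Z$, and put
\[
M:=(\C^g\times A)/\Lambda,\qquad
\gamma\cdot(y,a):=(y+\gamma,\ \varepsilon^{\nu(\gamma)}a).
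\]
This is a compact manifold of dimension $2g$ and a flat $A$-bundle over $S$.
Put $X:=M\times\C^N$, and let $\pi\colon X\to S\times\C^N$ be the projection.
Note that $\dim X=n$.

Take $\delta>0$ so small that $\Delta':=\{y\in\C^g\mid |y|<3\delta\}$ embeds in
$S$, and put $\Delta:=\{|y|<2\delta\}$. We identify the part of $X$ over
$\Delta'$ with $A\times\Delta'\times\C^N$, with coordinates $(a,y,w)$. Put
\[
X_0:=A\times\{0\}\times\C^N,\qquad \beta(w):=\frac{1}{4(1+|w|^2)} .
\]
The submanifold $X_0$ has dimension $d_0$. Define
\[
D:=\{(a,0,w)\in X_0\mid a\in V,\ |x(a)|\leq\beta(w)\},\qquad Y:=X\setminus D .
\]
The set $D$ is closed. As it lies in $X_0$, the manifold $Y$ is connected.

\begin{proposition}\label{prop:nonconvex}
$Y$ is not $(n-1)$-convex with corners.
\end{proposition}

\begin{proof}
An $(n-1)$-convex function has two positive Levi eigenvalues, so its
restriction to a smooth complex hypersurface has at least one. This
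restriction therefore has no local maximum. The same is true for a function
$\max_i\varphi_i$ with corners, since a local maximum of it at $p$ is a local
maximum of any $\varphi_i$ which attains the maximum value at $p$.

Suppose that $\varphi$ is a continuous exhaustion function of $Y$ which is
$(n-1)$-convex with corners outside a compact set. For $1/4\leq t\leq 1/3$, put
\[
H_t:=\{(a,y,w)\mid a\in V,\ x(a)=t,\ |y|\leq\delta,\ |w|\leq 1\}.
\]
This is a compact real hypersurface with boundary. Its interior is foliated by
complex hypersurfaces parallel to $L\times\C^g\times\C^N$. It lies in $Y$ for
$t>1/4$.

On $\partial H_t$ we have $|y|=\delta$ or $|w|=1$, and $\beta(w)=1/8$ in the
second case. Hence $\bigcup_{1/4\leq t\leq 1/3}\partial H_t$ is a compact subset
of $Y$, on which $\varphi$ is bounded. On the other hand, the points of $H_t$
with $y=0$ and $w=0$ tend to $D$ as $t\searrow 1/4$. Thus
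$\max_{H_t}\varphi\to\infty$. For $t$ close to $1/4$, this maximum is attained at
an interior point of $H_t$ outside the exceptional compact set. It is a local
maximum on the leaf through this point, which is a contradiction.
\end{proof}

\section{Cohomology of the neck}\label{sec:neck}

Let $\widehat A:={\rm Pic}^0(A)$. We identify its elements with unitary
characters of $\Lambda$, and use the same letter for a line bundle
$\chi\in\widehat A$ and its pull-back to $A\times\Delta'\times\C^N$.

\begin{definition}
A coherent sheaf $\cG$ on $X$ is \emph{admissible} if its restriction to
$A\times\Delta'\times\C^N$ is a finite direct sum of sheaves of the form
$\pi^*\cH\otimes\chi$, where $\cH$ is coherent on $\Delta'\times\C^N$ and
$\chi\in\widehat A$ is torsion.
\end{definition}

Let $B_R\subset\C^N$ be the open ball of radius $R$ centered at the origin. We
compare $Y$ with the manifold obtained by taking the width to be zero:
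\[
Y_R:=Y\cap(M\times B_R)\ \subset\ Y_R^0:=(M\setminus T)\times B_R .
\]
Here $T$ is placed in the fiber over $y=0$.

\begin{proposition}\label{prop:admissible}
Let $\cG$ be admissible. Then the restriction
$H^j(Y_R^0,\cG)\to H^j(Y_R,\cG)$ is bijective for all $j$ and $R$. In particular,
$H^j(Y_R,\cG)=0$ for $j\geq 2g$.
\end{proposition}

For an open set $U\subset I\times\Delta\times B_R$, denote by $\widetilde U$ its
preimage in $V\times\Delta\times B_R$. Let $Q^\bullet(U)$ be the quotient of the
complex of smooth $\C$-valued forms on $U$ by the differential ideal generated
by $dy_1,\dots,dy_g,dw_1,\dots,dw_N$. Its elements are the forms in $dx$,
$d\overline y_i$ and $d\overline w_i$, and its differential is
$dx\wedge\partial/\partial x+\db_{y,w}$. Proposition \ref{prop:admissible} rests
on the next two lemmas.

\begin{lemma}\label{lem:fourier}
Let $\chi\in\widehat A$ be torsion. If $\chi|_{\Lambda_0}$ is non-trivial, then
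$H^\bullet(\widetilde U,\chi)=0$. Otherwise there is an isomorphism
\[
H^\bullet(\widetilde U,\chi)\cong
{\textstyle\bigwedge^\bullet}\C^{g-1}\otimes H^\bullet(Q^\bullet(U))
\]
which is compatible with shrinking $U$.
\end{lemma}

\begin{proof}
Fix $z_0\in\C^g$ with $\xi(z_0)=1$, and write $z=u+xz_0$ with $u\in\ker\xi$. A
smooth $\chi$-valued $(0,j)$-form on $\widetilde U$ is a combination of constant
forms with coefficients
\[
f=\sum_m f_m(x,y,w)\,e^{2\pi\sqrt{-1}\,m(u)} .
\]
Here $m$ runs over a coset of $\Lambda_0^*$ in $k^{-1}\Lambda_0^*$, where $k$ is
the order of $\chi$. This coset contains $0$ if and only if
$\chi|_{\Lambda_0}$ is trivial. Smoothness of $f$ means that the $f_m$ are smooth
and that each of their derivatives decays faster than any power of $|m|$,
locally uniformly on $U$. As $\db$ commutes with translations in $u$, the
Dolbeault complex is the direct sum of the subcomplex $C_0$ with $m=0$ and the
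subcomplex $C'$ with $f_0=0$.

Put
$\overline\partial_v:=\partial/\partial\overline z_1-\partial/\partial\overline z_2$,
and let $\iota$ be the contraction with this vector field. Then
$\db\iota+\iota\db$ acts on the coefficients as $\overline\partial_v$. Since
$\C v\subset\ker\xi$, it multiplies $f_m$ by
\[
\pi\sqrt{-1}\,\bigl(m(v)+\sqrt{-1}\,m(\sqrt{-1}v)\bigr).
\]
By Lemma \ref{lem:dioph}, applied to $km$, the inverses of these numbers for
$m\neq 0$ grow at most polynomially. Hence $\db\iota+\iota\db$ is an
automorphism of the complex $C'$. It is also null-homotopic, so $C'$ is
acyclic.

If $\chi|_{\Lambda_0}$ is non-trivial, then $C_0=0$. Otherwise, complete
$\db\xi$ to a basis $\db\xi,\theta_1,\dots,\theta_{g-1}$ of the constant
$(0,1)$-forms on $\C^g$. For a function $f_0(x,y,w)$, we have
$\db f_0=(\partial f_0/\partial x)\,\db\xi+\db_{y,w}f_0$. Replacing $\db\xi$ by
$dx$ therefore identifies $C_0$ with
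$\bigwedge^\bullet(\theta_1,\dots,\theta_{g-1})\otimes Q^\bullet(U)$.
\end{proof}

We apply this to the following two subsets of $I\times\Delta\times B_R$:
\[
U_0:=\{(x,y)\neq(0,0)\}\ \supset\ U_1:=\{y\neq 0\ \text{ or }\ |x|>\beta(w)\}.
\]

\begin{lemma}\label{lem:homotopy}
The restriction $Q^\bullet(U_0)\to Q^\bullet(U_1)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
For $0\leq t\leq 1$, define a smooth map on $U_0$ by
\[
h_t(x,y,w):=\Bigl((1-t)x+\frac{t}{3}\cdot\frac{x}{\sqrt{x^2+|y|^2}},\ y,\ w\Bigr).
\]
The first component belongs to $I$. When $y=0$, its absolute value lies between
$|x|$ and $1/3$. As $\beta\leq 1/4$, we get $h_t(U_0)\subset U_0$,
$h_t(U_1)\subset U_1$ and $h_1(U_0)\subset U_1$. Thus $h_1$ is a homotopy inverse
of the inclusion $U_1\subset U_0$. The homotopy leaves $y$ and $w$ unchanged.
Hence the pull-backs $h_t^*$ and the usual homotopy operator on differential
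forms preserve the ideal generated by the $dy_i$ and $dw_i$. The homotopy
formula then descends to $Q^\bullet$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:admissible}]
By Lemmas \ref{lem:fourier} and \ref{lem:homotopy}, the restriction
\begin{equation}\label{eq:restr}
H^\bullet(\widetilde U_0,\cG)\to H^\bullet(\widetilde U_1,\cG)
\end{equation}
is bijective when $\cG$ is replaced by a torsion line bundle $\chi$.

Let $\cH$ be coherent on $\Delta'\times\C^N$. By Cartan's theorems and the
syzygy theorem, its restriction to $\Delta\times B_R$ has a finite resolution
by direct summands of free sheaves of finite rank. As $\pi$ is flat, the five
lemma shows that \eqref{eq:restr} is bijective for $\pi^*\cH\otimes\chi$. It is
thus bijective for every admissible $\cG$. Since
\[
Y_R^0=Y_R\cup\widetilde U_0,\qquad Y_R\cap\widetilde U_0=\widetilde U_1,
\]
the first assertion follows from the Mayer--Vietoris sequence.

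The manifold $M\setminus T$ is connected and non-compact of dimension $2g$, so it
is $2g$-complete \cite{GW}. Adding a strictly plurisubharmonic exhaustion
function of $B_R$, we see that $Y_R^0$ is $2g$-complete. The second assertion
now follows from \cite{AG}.
\end{proof}

\section{Coherent sheaves on $X$}\label{sec:sheaves}

In this section we prove the following.

\begin{proposition}\label{prop:allX}
For every coherent sheaf $\cF$ on $X$ and every $R>0$, we have
$H^j(Y_R,\cF)=0$ for $j\geq d_0+2$.
\end{proposition}

We use Grauert's theorems on direct images and base change, and the following
two facts.

\begin{enumerate}
\item[(F1)] If a coherent sheaf on a complex manifold has support of dimension
at most $d$, then its cohomology vanishes in degrees $>d$ (see \cite{D}).
\item[(F2)] Let $W\to P$ be a holomorphic map between second countable complex
manifolds, and let $\cH$ be coherent on $W$. The points where $\cH$ is not flat
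over $P$ form an analytic set, whose image in $P$ has measure zero (Frisch
\cite[\S IV]{F}).
\end{enumerate}

\subsection{Subvarieties}

\begin{lemma}\label{lem:subvar}
An irreducible analytic subset $Z$ of $X$ either has dimension at most $d_0$,
or is of the form $M\times Z'$ with $Z'\subset\C^N$ irreducible.
\end{lemma}

\begin{proof}
First let $W\subsetneq M$ be an irreducible analytic subset. Its image in $S$ is
a point or $S$. In the first case $W$ lies in a fiber. In the second case the
general fiber of $W\to S$ is a proper analytic subset of $A$, so it is finite.
In both cases $\dim W\leq g$.

The image $Z'$ of $Z$ in $\C^N$ is analytic and irreducible, as $M$ is compact.
If $Z\neq M\times Z'$, the general fiber of $Z\to Z'$ is a proper analytic subset
of $M$. Hence $\dim Z\leq g+N=d_0$.
\end{proof}

Let $\widehat M\to S$ be the flat bundle formed by the groups ${\rm Pic}^0$ of
the fibers of $M\to S$. It is the quotient of $\C^g\times\widehat A$ by
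$\gamma\cdot(y,\chi)=(y+\gamma,\widehat\varepsilon^{\,\nu(\gamma)}\chi)$, where
$\widehat\varepsilon:=(\varepsilon^{-1})^*$. The action of $\widehat\varepsilon$
on the Lie algebra $H^1(A,\cO_A)$ is diagonalizable, and none of its
eigenvalues is a root of unity.

\begin{lemma}\label{lem:multisection}
Let $W\subset\widehat M$ be an irreducible analytic subset such that $W\to S$ is
surjective and generically finite. Then all points of $W$ are torsion points of
the fibers.
\end{lemma}

\begin{proof}
The map $W\to S$ is a finite unramified covering outside a proper analytic
subset of $S$, that is, outside a finite set. The preimage in $\C^g$ of the
complement of this set is simply connected. On it, a branch of $W$ is a
holomorphic map $\phi$ to $\widehat A$, and $\phi$ lifts to a map
$\widetilde\phi$ to $H^1(A,\cO_A)$. By Hartogs' theorem, $\widetilde\phi$
extends to $\C^g$. As there are finitely many branches,
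\[
\phi(y+\gamma)=\widehat\varepsilon^{\,\nu(\gamma)}\phi(y)
\]
holds for all $\gamma$ in a subgroup $\Lambda'\subset\Lambda$ of finite index.

Let $f$ be a first partial derivative of a component of $\widetilde\phi$ with
respect to an eigenbasis of $\widehat\varepsilon$. Then
$f(y+\gamma)=\kappa^{\nu(\gamma)}f(y)$ for $\gamma\in\Lambda'$, where $\kappa$ is
not a root of unity. Suppose that $f\not\equiv 0$. The torus $\C^g/\Lambda'$
contains no divisor, so $f$ has no zero. Moreover $d\log f$ is periodic, so
$\log f$ is an affine function. Its linear part $\ell$ satisfies
\[
\ell(\gamma)=\nu(\gamma)\log\kappa+2\pi\sqrt{-1}\,\nu'(\gamma)
\qquad(\gamma\in\Lambda')
\]
for a homomorphism $\nu'\colon\Lambda'\to\Z$. We have $\ell\neq 0$, because
$\kappa$ is not a root of unity. The complex hyperplane $\ker\ell$ contains the
group $\ker\nu\cap\ker\nu'$, whose rank is at least $2g-2$. It thus defines a
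subtorus of codimension one in $\C^g/\Lambda'$, which is impossible.

Hence $\phi$ is constant. Its value is fixed by $\widehat\varepsilon^{\,l}$ for
some $l>0$. As $\widehat\varepsilon^{\,l}-1$ is an isogeny, this value has finite
order $k$. The $k$-torsion points form an analytic subset of $\widehat M$ which
contains a non-empty open subset of $W$, so it contains $W$.
\end{proof}

\subsection{Approximation by admissible sheaves}

Call a vector bundle on $A$ \emph{homogeneous} if it is a successive extension
of flat line bundles. A non-trivial flat line bundle has no cohomology.
Therefore a homogeneous bundle $E$ is a finite direct sum
$\bigoplus_\chi\chi\otimes E_\chi$, where $E_\chi$ is a successive extension of
trivial line bundles. A non-zero section of $E_\chi$ vanishes nowhere. We
obtain:

\begin{enumerate}
\item[(H1)] The three conditions $E_\chi\neq 0$,
$H^0(A,E\otimes\chi^{-1})\neq 0$ and $H^g(A,E\otimes\chi^{-1})\neq 0$ are
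equivalent.
\item[(H2)] The evaluation map
$\bigoplus_\chi H^0(A,E\otimes\chi^{-1})\otimes\chi\to E$ is injective at every
point of $A$.
\end{enumerate}

\begin{lemma}\label{lem:structure}
Let $Z'\subset\C^N$ be an irreducible analytic subset, and let $\cF$ be a coherent
sheaf of positive rank on the reduced space $Z:=M\times Z'$. Assume that $\cF$ is
reflexive on $M\times Z^\circ$, where $Z^\circ$ is a non-empty Zariski open subset
of $Z'_{\rm reg}$. Then there are an admissible $\cO_Z$-module $\cG$ of positive
rank and a morphism $\cG\to\cF$ whose kernel has rank zero.
\end{lemma}

\begin{proof}
Put $P:=S\times Z^\circ$. For $p\in P$, let $A_p$ be the fiber of $\pi$, and let
$\cF_p$ be the analytic restriction of $\cF$ to $A_p$. It is non-zero, since
$\Supp\cF=Z$.

\emph{Step 1: the general fiber.} Locally on the manifold $M\times Z^\circ$,
there is an exact sequence
\[
0\to\cF\to\cO^{a}\to\cO^{b}\to\mathcal{C}\to 0 .
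\]
Apply (F2) to $\mathcal{C}$ on countably many open sets. For almost every $p$,
the sheaf $\cF$ is then flat over $P$ along $A_p$, and these sequences remain
exact on $A_p$. Hence $\cF_p$ is reflexive, and it is a homogeneous bundle by
Theorem \ref{thm:voisin}. By flatness, $\cF$ is locally free along $A_p$.

Over a ball in $S$ on which $M$ is trivialized, put
$\cH_\chi:=\pi_*(\cF\otimes\chi^{-1})$ for torsion $\chi\in\widehat A$. There are
countably many such $\chi$. By the base change theorem, for almost every $p$
each $\cH_\chi$ is locally free near $p$, with fiber
$H^0(A_p,\cF_p\otimes\chi^{-1})$. We call $p$ \emph{general} if it has all the
properties obtained in this step.

\emph{Step 2: some $\cH_\chi$ has positive rank.} Consider
\[
\Sigma:=\{(p,\chi)\in\widehat M\times Z^\circ\mid
H^g(A_p,\cF_p\otimes\chi^{-1})\neq 0\}.
\]
Locally over $S$, tensor $\cF$ with the inverse of the Poincar\'e bundle on
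$A\times\widehat A$, and take the $g$-th direct image along $A$. This functor is
right exact, since $\dim A=g$, and so it commutes with restriction to points.
Thus $\Sigma$ is the support of a coherent sheaf, and is analytic. By (H1), its
fiber over a general $p$ is finite and non-empty.

By Fubini's theorem, for almost every $w\in Z^\circ$, the compact analytic set
$\Sigma_w\subset\widehat M$ has a finite non-empty fiber over almost every point
of $S$. One of its irreducible components is then surjective and generically
finite over $S$. By Lemma \ref{lem:multisection}, each fiber of $\Sigma_w\to S$
contains a torsion point. Hence there is a torsion $\chi\in\widehat A$ such that
$(p,\chi)\in\Sigma$ for all $p$ in a subset of $\Delta'\times Z^\circ$ of positive
measure. This subset contains a general $p$. By (H1), $\cH_\chi$ is locally free
of positive rank near $p$.

\emph{Step 3: the sheaf $\cG$.} Let $k$ be the order of this $\chi$. Over each
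trivializing ball in $S$, consider the evaluation map
\[
\cG:=\bigoplus_{\chi'\in\widehat A[k]}
\pi^*\pi_*\mathcal{H}om(\chi',\cF)\otimes\chi'\ \longrightarrow\ \cF .
\]
Each summand, together with its map to $\cF$, depends only on the isomorphism
class of $\chi'$. A change of trivialization permutes $\widehat A[k]$. These maps
therefore glue to a morphism $\cG\to\cF$ on $X$, and $\cG$ is an admissible
$\cO_Z$-module. It has positive rank by Step 2. Along $A_p$ for a general $p$,
both sheaves are locally free, and the map is pointwise injective by (H2). As
$Z$ is irreducible, the kernel has rank zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:allX}}

Fix $R$. For a coherent sheaf $\cF$ on $X$, let $\dim_R\cF$ be the dimension of
$\Supp\cF\cap(M\times B_R)$. Let $\cV$ be the class of coherent sheaves on $X$
with $H^j(Y_R,\cF)=0$ for all $j\geq d_0+2$. It has the following properties.

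\begin{enumerate}
\item[(a)] $\cV$ contains every $\cF$ with $\dim_R\cF\leq d_0+1$, by (F1).
\item[(b)] $\cV$ contains the admissible sheaves, by Proposition
\ref{prop:admissible} and \eqref{eq:numbers}.
\item[(c)] $\cV$ is closed under extensions. If $\cF'\subset\cF$ both belong to
$\cV$, then so does $\cF/\cF'$.
\item[(d)] If $\cF'\subset\cF$, $\cF\in\cV$ and $\dim_R(\cF/\cF')\leq d_0$, then
$\cF'\in\cV$.
\end{enumerate}
The last two follow from the long exact sequence and (F1).

We show $\cF\in\cV$ by induction on $d:=\dim_R\cF$. By (a), we may assume that
$d\geq d_0+2$. Only finitely many irreducible components of $\Supp\cF$ meet the
compact set $M\times\overline{B_R}$. By the Nullstellensatz, some product of
their ideal sheaves annihilates $\cF$ near this set. Filtering $\cF$ by the
partial products and using (c), we may assume that $\cF$ is an $\cO_Z$-module,
where $Z$ is reduced and irreducible of dimension $d$. By Lemma
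\ref{lem:subvar}, $Z=M\times Z'$.

We now use a second induction, on the rank of $\cF$ over $Z$. All $\cO_Z$-modules
of rank zero belong to $\cV$ by the first induction. So we may assume that $\cF$
is torsion-free of positive rank. Let $\cF^{**}$ be its double dual over $\cO_Z$,
and put $\mathcal{Q}:=\cF^{**}/\cF$.

By Lemma \ref{lem:subvar}, each of the finitely many components of
$\Supp\mathcal{Q}$ meeting $M\times\overline{B_R}$ either has dimension at most
$d_0$, or is of the form $M\times Z''$ with $Z''\subsetneq Z'$. Choose
$f\in\cO(\C^N)$ which vanishes on these sets $Z''$ but not identically on $Z'$.
After replacing $f$ by a power, the Nullstellensatz gives
$\dim_R(f\mathcal{Q})\leq d_0$. Put
\[
\cF_1:=\cF+f\cF^{**}.
\]
Since $\cF_1/\cF=f\mathcal{Q}$, it suffices by (d) to show that $\cF_1\in\cV$.

Over $Z^\circ:=Z'_{\rm reg}\cap\{f\neq 0\}$, the sheaf $\cF_1$ equals $\cF^{**}$
and is reflexive. Let $\cG\to\cF_1$ be given by Lemma \ref{lem:structure}. Its
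kernel has rank zero, and so belongs to $\cV$. By (b) and (c), its image belongs
to $\cV$. Its cokernel has smaller rank than $\cF$, and belongs to $\cV$ by the
second induction. Hence $\cF_1\in\cV$ by (c).
\qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}
\label{sec:proof}

It remains to pass from sheaves on $X$ to sheaves on $Y$. For a coherent sheaf
$\cF$ and $k\geq 0$, let $\cF_{[k]}\subset\cF$ be the subsheaf of sections whose
support has dimension at most $k$. It is coherent, and its support has
dimension at most $k$. The \emph{absolute gap sheaf} $\cF^{[k]}$ is the sheaf
associated with the presheaf
\[
U\mapsto\varinjlim_{E}\,\Gamma(U\setminus E,\cF),
\]
where $E$ runs over the analytic subsets of $U$ of dimension at most $k$.

\begin{theorem}[Siu \cite{S1,S2}, Frisch--Guenot \cite{FG}]\label{thm:gap}
Let $W$ be a complex manifold.\\
$(1)$ Let $\cF$ be coherent on $W$ with $\cF_{[k+1]}=0$. Then $\cF^{[k]}$ is
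coherent, contains $\cF$, and is equal to its own $k$-th absolute gap sheaf. The
support of $\cF^{[k]}/\cF$ has dimension at most $k$.\\
$(2)$ Let $E\subset W$ be an analytic subset of dimension at most $k-1$, and let
$\cF$ be coherent on $W\setminus E$ with $\cF^{[k]}=\cF$. Then the direct image of
$\cF$ on $W$ is coherent.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}

Property $(ii)$ is Proposition \ref{prop:nonconvex}. To prove $(i)$, let $\cF$ be
a coherent sheaf on $Y$, and let $j\geq d_0+3$. Put
\[
\cF_1:=\cF/\cF_{[d_0+2]},\qquad \cF_2:=\cF_1^{[d_0+1]} .
\]
By Theorem \ref{thm:gap} $(1)$, $\cF_2$ is coherent, and $\cF_2/\cF_1$ is
supported in dimension at most $d_0+1$. Hence (F1) gives
\[
H^j(Y,\cF)\cong H^j(Y,\cF_1)\cong H^j(Y,\cF_2).
\]

Recall that $X\setminus X_0\subset Y$ and $\dim X_0=d_0$. By Theorem
\ref{thm:gap} $(2)$, the direct image $\widetilde\cF$ on $X$ of
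$\cF_2|_{X\setminus X_0}$ is coherent. Since $\cF_2^{[d_0+1]}=\cF_2$, local sections
of $\cF_2$ extend uniquely across $X_0\cap Y$. Thus $\widetilde\cF|_Y=\cF_2$.

Finally, $Y$ is the increasing union of the open sets $Y_R$ for $R=1,2,\dots$.
This gives the exact sequence
\[
0\to{\varprojlim_R}^{1}\,H^{j-1}(Y_R,\widetilde\cF)\to H^j(Y,\widetilde\cF)
\to\varprojlim_R H^j(Y_R,\widetilde\cF)\to 0 .
\]
As $j-1\geq d_0+2$, both outer terms vanish by Proposition \ref{prop:allX}.
Therefore $H^j(Y,\cF)=0$.
\qed

\subsection{Proof of Corollary \ref{cor:main}}

For $q\geq 9$, take $n=q+1$. Then $\lfloor 2n/3\rfloor+3\leq q$, so $Y$ is
cohomologically $q$-complete, and it is not $q$-convex with corners. The second
assertion holds because $(n-1)-(\lfloor 2n/3\rfloor+3)$ tends to infinity with
$n$.
\qed

\appendix

\section{Remarks on the torus $A$}

The facts below are known. We include proofs for convenience.

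\subsection{The number field and the Hodge classes}\label{app:field}

Choose a monic integral polynomial of degree $2g$ whose reductions modulo $2$,
$3$ and $5$ are separable and have irreducible factors of degrees
\[
(2g),\qquad (1,\,2g-1),\qquad (1,\,2,\,2g-3),
\]
respectively. Its Galois group is $2$-transitive and contains a transposition,
so it is $\mathfrak{S}_{2g}$. After adding a large multiple of $30$ to the
constant term, the polynomial has no real root. It then defines a field $K$ as
required in \S\ref{sec:constr}.

\begin{lemma}[cf. \cite{V2}]\label{lem:hodge}
The torus $A$ has no non-zero rational Hodge class of degree $2p$ for $0<p<g$.
In particular, every proper analytic subset of $A$ is finite.
\end{lemma}

\begin{proof}
The embeddings $\sigma\colon K\to\overline\Q\subset\C$ form a basis $\{e_\sigma\}$
of $H^1(A,\overline\Q)={\rm Hom}_\Q(K,\overline\Q)$. The classes $e_{\sigma_i}$ have
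type $(1,0)$, and the others have type $(0,1)$. For a set $J$ of $2p$ embeddings,
$K^*$ acts on $e_J:=\bigwedge_{\sigma\in J}e_\sigma$ by the character
$\prod_{\sigma\in J}\sigma$. These characters are distinct, because $K$ is Zariski
dense in $K\otimes_\Q\C=\C^{2g}$.

The $\overline\Q$-span of the Hodge classes of degree $2p$ is stable under $K^*$,
so it is spanned by some of the $e_J$. It is also stable under the Galois
group, which permutes the sets $J$ transitively. Hence it is zero or all of
$H^{2p}(A,\overline\Q)$. The second case is impossible, since $H^{2p}(A,\C)$ is
not purely of type $(p,p)$. The last assertion follows because a subvariety of
a compact K\"ahler manifold has a non-zero fundamental class.
\end{proof}

\subsection{Reflexive sheaves}

We recall the argument of \cite{V1} for Theorem \ref{thm:voisin}. Let $\cF\neq 0$
be reflexive, and let $\cF'$ be a non-zero saturated subsheaf of minimal rank.
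Then $\cF'$ is reflexive, and it is stable because it has no non-zero subsheaf
of smaller rank. Its first two rational Chern classes are Hodge classes, so
they vanish. By Bando and Siu \cite[Corollary 3]{BS}, $\cF'$ is a unitary flat
vector bundle. As $\pi_1(A)$ is abelian, it is a line bundle $\chi$.

The quotient $\mathcal{Q}:=\cF/\chi$ is torsion-free. By induction on the rank,
$\mathcal{Q}^{**}$ is a successive extension of flat line bundles. The sheaf
$\mathcal{Q}^{**}/\mathcal{Q}$ has finite support. Since $g\geq 3$, we get
${\rm Ext}^i(\mathcal{Q}^{**}/\mathcal{Q},\chi)=0$ for $i\leq 2$, and hence
${\rm Ext}^1(\mathcal{Q}^{**},\chi)\cong{\rm Ext}^1(\mathcal{Q},\chi)$. Thus $\cF$
embeds in an extension of $\mathcal{Q}^{**}$ by $\chi$, with a cokernel of finite
support. As $\cF$ is reflexive, it is equal to this extension.

\end{document}
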